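\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cl}{\mathcal L}
\newcommand{\ct}{\mathcal T}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Optimal estimates for the Kuramoto-Sivashinsky equation]
{The Kuramoto-Sivashinsky equation in $R^1$: uniform estimates of the high-frequency tails and optimal Sobolev and $L^\infty$ bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the large time behavior of mean zero, $L$-periodic solutions of the Kuramoto-Sivashinsky (KS) equation. The main result is a Gevrey estimate of the high-frequency tails whose frequency scale does not depend on $L$. It yields the optimal bound $\|u(t)\|_{\dot H^s}\le C_sL^{1/2}$ for every $s>0$. We also prove that $\|u(t)\|_{L^\infty}\le C\log L$, that $\|u(t)\|_{L^2}\le C(L\log L)^{1/2}$, and that the time averaged energy per unit length is bounded independently of $L$. The best previous $L^2$ bound was $CL^{5/6}$. Finally, we construct solutions on the global attractor which reach the size $c\log L$. Thus the $L^\infty$ estimate is sharp, and the attractor is not bounded uniformly in $L$.
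\end{abstract}

\maketitle

\section{Introduction}
The Kuramoto-Sivashinsky equation
\begin{equation}\label{ks}
\left\{\begin{array}{l}
u_t+u_{xxxx}+u_{xx}+uu_x=0,\\
u(t,x+L)=u(t,x),\quad \int_0^Lu(t,x)\,dx=0,\\
u(0,\cdot)=u_0\in L^2(0,L)
\end{array}\right.
\end{equation}
describes unstable flame fronts \cite{Siv} and phase turbulence in reaction-diffusion systems \cite{KT}. It is globally well-posed, and its solutions are smooth for $t>0$. It has a global attractor $\mathcal A_L$, made of the values of the solutions which are defined and bounded for all $t\in\R$. We are interested in the size of the solutions when $L$ is large.

Most of the work on this question concerns $H=\limsup_{t\to\infty}\|u(t)\|_{L^2}$. Nicolaenko, Scheurer and Temam \cite{NST} showed $H\lesssim L^{5/2}$ for odd data, and Goodman \cite{Go} did so for general data. This was improved to $L^{8/5}$ in \cite{CEES}, to $L^{3/2}$ in \cite{BG} and to $o(L^{3/2})$ by Giacomelli and Otto \cite{GO}. Otto \cite{Otto}, and then Goldman, Josien and Otto \cite{GJO}, bounded the root mean square in time of $\|u\|_{L^2}$ by $L^{5/6}$, and that of $\|u\|_{\dot H^s}$, $1/3<s\le2$, by $L^{1/2}$, both up to powers of $\log L$. The best current result is $H\lesssim L^{5/6}$, due to Ingimarson, Kukavica and Xu \cite{IKX}. Their energy inequality also removes the logarithms from these averages.

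The known bounds for derivatives at a fixed time are derived from $H$. Collet, Eckmann, Epstein and Stubbe \cite{CEES2} proved analyticity in a strip of width $cL^{-16/25}$. Stanislavova and Stefanov \cite{SS} showed that the Fourier tail decays rapidly beyond the frequency $H^{2/5}$, and deduced $\|u(t)\|_{H^s}\lesssim H^{1+2s/5}$. With the result of \cite{IKX}, this gives $\|u(t)\|_{H^s}\lesssim L^{5/6+s/3}$ and $\|u(t)\|_{L^\infty}\lesssim L$.

Numerical simulations, and the uniform bound of Michelson \cite{Mi} for steady states, have led to much stronger conjectures (see \cite{GJO}, \cite{IKX} and \cite{SS} respectively):
\begin{gather}
\limsup_{T\to\infty}\frac1{LT}\int_1^T\|u(t)\|_{\dot H^s}^2\,dt\le C_s\qquad(s\ge0),\label{c1}\\
\limsup_{t\to\infty}\|u(t)\|_{L^2}\le CL^{1/2},\label{c2}\\
\limsup_{t\to\infty}\|u(t)\|_{L^\infty}\le C.\label{c3}
\end{gather}

Our main result removes the dependence on $L$ from the frequency scale in \cite{SS}. Here $P_{>M}$ is the projection on the modes $e^{i\xi x}$ with $|\xi|>M$, and $C,c$ are positive absolute constants. In particular, they do not depend on $u_0$.

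\begin{theorem}\label{t1}
Let $L\ge2$, let $u$ solve \eqref{ks} and let $t\ge L+10$. Then for every $M\ge1$,
\begin{equation}\label{tail}
\|P_{>M}u(t)\|_{L^2}\le CL^{1/2}\exp\Big(-c\max\big\{M^{3/4},\,M(\log L)^{-1/3}\big\}\Big).
\end{equation}
Moreover, $\|\p_x^nu(t)\|_{L^\infty}\le C^nn!(\log L)^{1+n/3}$ for $n\ge1$, so that $u(t)$ is analytic in a strip of width $c(\log L)^{-1/3}$.
\end{theorem}

\begin{corollary}\label{cor1}
Under the same assumptions, $\|u(t)\|_{\dot H^s}\le C_sL^{1/2}$ for every $s>0$.
\end{corollary}

Next, we have estimates for $u$ itself.

\begin{theorem}\label{t2}
Under the same assumptions,
\begin{equation}\label{low}
\|u(t)\|_{L^\infty}\le C\log L,\qquad\|u(t)\|_{L^2}\le C(L\log L)^{1/2},
\end{equation}
and for every $T\ge L$,
\begin{equation}\label{mean}
\frac1T\int_t^{t+T}\|u(s)\|_{L^2}^2\,ds\le CL.
\end{equation}
\end{theorem}

The logarithm in the $L^\infty$ bound cannot be removed.

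\begin{theorem}\label{t3}
For all sufficiently large $L$,
$$c\log L\le\sup_{v\in\mathcal A_L}\|v\|_{L^\infty}\le C\log L.$$
\end{theorem}

\noindent{\bf Remarks:}
\begin{enumerate}
\item Corollary \ref{cor1} and \eqref{mean} prove the conjecture \eqref{c1} for all $s\ge0$. Both are optimal, as the steady rolls of Section \ref{s61} show.
\item The conjecture \eqref{c2} is proved here only up to the factor $(\log L)^{1/2}$.
\item By Theorem \ref{t3}, there is no absorbing ball in $L^\infty$ with radius independent of $L$. So \eqref{c3} is false if it is required to hold uniformly for bounded sets of data. We do not know whether one trajectory can reach the size $c\log L$ at arbitrarily large times, so \eqref{c3} for individual trajectories is not decided.
\end{enumerate}

The upper bounds come from one fact: the primitive of $u$ obeys the Hopf-Lax formula for $\phi_t+\frac12\phi_x^2=0$, up to an error that is bounded per unit time (Proposition \ref{p1}). The idea that large solutions of KS behave like entropy solutions of Burgers' equation is from \cite{GO}. The quartic term that drives our proof is a weighted form of the one used by De Lellis, Otto and Westdickenberg \cite{DOW} to pass from a single entropy inequality to the viscosity property. The local variance of $u$, which appears in Lemma \ref{l1}, is also used in \cite{IKX}.

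Theorem \ref{t3} was suggested by the work of Khanin, Khmelev and Sobolevskii \cite{KKS}, where a bounded potential produces logarithmically large velocities in a Hamilton-Jacobi equation. Our solutions are modulated rolls. The modulation theory of KS rolls goes back to Frisch, She and Thual \cite{FST}, see also \cite{NR}. The change of variables that we use is standard in the stability theory of periodic waves, see \cite{BJNRZ}.

\section{Preliminaries}
No constant will depend on the data. By shifting the initial time slightly, we may therefore assume that $u$ is smooth up to $t=0$.

\subsection{The integrated equation and its symmetries}
We have $u=\phi_x$, where $\phi$ is periodic and solves, with $\al=1$,
\begin{equation}\label{hj}
\phi_t+\phi_{xxxx}+\al\phi_{xx}+\tfrac12\phi_x^2=0,\qquad0\le\al\le1.
\end{equation}
By a solution of \eqref{hj} we mean a smooth solution for which $u=\phi_x$ is periodic, with any period and any mean. This class is invariant under translations, addition of constants, and the maps
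$$
\phi\mapsto\phi(t,x+pt)-px-\tfrac12p^2t,\qquad\phi\mapsto r^2\phi(r^4t,rx)\quad(0<r\le1).
$$
The first is the Galilean transformation. The second is the scaling, which replaces $\al$ by $\al r^2$.

\subsection{The Hopf-Lax operator}
For $\tau>0$ let
$$S_\tau f(x)=\inf_y\Big\{f(y)+\frac{(x-y)^2}{2\tau}\Big\}.$$
These operators form a semigroup, preserve order and commute with the addition of constants. Also $S_\tau f\le f$, $\inf S_\tau f=\inf f$ and $(S_\tau f)''\le1/\tau$. Under the symmetries above, $S_\tau\phi(t)$ transforms in the same way as $\phi(t+\tau)$.

Let $\eta$ be the multiple of $e^{-1/(1-x^2)}\mathbf 1_{|x|<1}$ with integral one. Set $\eta_\si(x)=\si^{-1/4}\eta(\si^{-1/4}x)$ and $\phi^\si=\eta_\si*\phi$. The scaling with $r=\si^{1/4}$ turns $\phi^\si$ and $S_\si$ into $\phi^1$ and $S_1$.

\begin{lemma}\label{l1}
Let $\phi$ solve \eqref{hj}, $0<\si\le1$ and $s<t$. Then
\begin{gather}
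\phi^\si(t)\le S_{t-s}\phi^\si(s)+C\si^{-3/2}(t-s),\label{sub}\\
\int_s^t\eta_\si*u^2\,dt'\le4\big(\phi^\si(s)-\phi^\si(t)\big)+C\si^{-3/2}(t-s),\label{en}\\
S_\si\phi(t)\le S_\si\phi^\si(t)+\tfrac12\si^{-1/2}.\label{jen}
\end{gather}
\end{lemma}
\begin{proof}
By scaling, we take $\si=1$. Let $\bar u=\eta*u$ and $\Theta=\eta*u^2-\bar u^2\ge0$. Since $\int(\eta'^2+\eta'''^2)/\eta<\infty$, Cauchy-Schwarz gives
$$|\al\phi^1_{xx}+\phi^1_{xxxx}|=\Big|\int(\al\eta'+\eta''')(z)\big(u(x-z)-\bar u(x)\big)dz\Big|\le C\Theta^{1/2}\le\tfrac14\Theta+C.$$
Hence $\phi^1_t+\frac12(\phi^1_x)^2+\frac14\Theta\le C$. Integration along line segments gives \eqref{sub}, and integration at fixed $x$ gives \eqref{en}. For \eqref{jen}, average the inequality $S_1\phi(x)\le\phi(y+z)+\frac12(x-y-z)^2$ against $\eta(z)$.
\end{proof}

\subsection{Local regularity}
Write $Q_r=[-r^4,0]\times[-r,r]$. In the next lemma, it will be essential that $7/5<3/2$.

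\begin{lemma}\label{l2}
Let $u=\phi_x$, where $\phi$ solves \eqref{hj} in $Q_1$, and let $K\ge1$.
\begin{itemize}
\item[(a)] If $|u|\le K$ in $Q_1$, then $|\p_x^nu|\le C_K^{n+1}n!$ in $Q_{1/2}$ for all $n\ge0$.
\item[(b)] If $\iint_{Q_1}u^2\le K$, then $|u|\le CK^{7/5}$ in $Q_{1/4}$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) If $z_t+z_{xxxx}+\al z_{xx}=f_x$ in $Q_\delta$, $\delta\le1$, then
$$|z_x(0,0)|\le C\big(\delta^{-1}\sup|z|+\delta^2\sup|f|\big).$$
To see this, scale to $\delta=1$, multiply by a cutoff and use Duhamel's formula. The fundamental solution $G$ is smooth away from the origin, and $\|G_{xx}(t)\|_{L^1}\le Ct^{-1/2}$ for $t\le1$.

Let $N_n=\sup_{0\le d\le1}d^n\|\p_x^nu\|_{L^\infty(Q_{1-d})}/n!$. We apply the estimate at the points of $Q_{1-d}$, with $z=\p_x^nu$, $f=-\frac12\p_x^n(u^2)$ and $\delta=d/(n+1)$. Since $(1+1/n)^n\le e$, we get
$$N_{n+1}\le C\Big(N_n+\sum_{j=0}^nN_jN_{n-j}\Big).$$
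By comparison with the Catalan recursion, $N_n\le C_K^{n+1}$.

(b) Let $0\le\zeta\le1$ be a cutoff, equal to $1$ on $Q_{1/2}$ and to $0$ near the parabolic boundary of $Q_1$. Put $z=\zeta^4u$, and let $\|\cdot\|$ be the norm of $L^2(-1,1)$. Multiply the equation for $u$ by $\zeta^8u$ and integrate by parts, using $\int\zeta^6u_x^2\le\ve\|\zeta^4u_{xx}\|^2+C_\ve\|u\|^2$. This gives
$$\p_t\|z\|^2+c\|z_{xx}\|^2\le C\|u\|^2+C\int\zeta^7|u|^3.$$
Since $\|z\|_{L^\infty}\le C\|z\|^{3/4}\|z_{xx}\|^{1/4}$, the last integral is at most
$$\|z\|_{L^\infty}\|z\|^{1/4}\|u\|^{7/4}\le C\|z\|\,\|z_{xx}\|^{1/4}\|u\|^{7/4}.$$
Thus $E=\sup_t\|z\|^2+\int\|z_{xx}\|^2dt$ satisfies $E\le CK+CE^{5/8}K^{7/8}$, whence $E\le CK^{7/3}$.

Now maximize $d^3|u(X)|$ over $0\le d\le1/2$ and $X\in Q_{1/2-d}$, and let $A=|u(X)|$ at the maximum. Then $|u|\le64d^3A$ in $Q_{1/4}$, so we may assume $d^3A>8$. In that case $r=A^{-1/3}<d/2$ and $|u|\le8A$ in $X+Q_r$. By (a) and scaling, $|u|\ge A/2$ on an interval of length $cr$ around $X$. So $cA^{5/3}\le E$, that is, $A\le CK^{7/5}$.
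\end{proof}

\section{An approximate Hopf-Lax formula for the KS equation}
In this section we prove a converse to \eqref{sub}.

\begin{proposition}\label{p1}
Let $\phi$ be a periodic solution of \eqref{hj} on $[0,\infty)$. For $0<\si\le1$ and $t\ge8\si$,
\begin{equation}\label{super}
S_{2\si}\phi^\si(t-\si)\le S_\si\phi(t)+C\si^{-1/2}.
\end{equation}
\end{proposition}

Fix $T$, and let $V$ be the smallest constant for which \eqref{super} holds for all $\si\le1$ and $8\si\le t\le T$. It is finite, because $\phi$ is bounded for $t\le T$. We show that $V\le CV^{19/20}\log V$ whenever $V$ exceeds a large absolute constant. This proves the proposition.

\subsection{Normalization}
Fix $\si$, $t$ and the point $x$ at which \eqref{super} is to be checked. By scaling and translation, we take $\si=1$ and $t=0$, with $\phi$ defined on $[-8,0]$. We translate the minimizing point for $S_1\phi(0)(x)$ to the origin, and apply a Galilean transformation which moves $x$ to the origin. After adding a constant,
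$$\phi(0,0)=0,\qquad\phi(0,y)\ge-y^2/2,$$
and we have to prove
\begin{equation}\label{goal}
S_2\phi^1(-1)(0)\le CV^{19/20}\log V.
\end{equation}
Let $\psi=\phi^{1/2}$. The definition of $V$, used at half the scale, gives
\begin{equation}\label{hyp}
S_1\psi(s-\tfrac12)\le S_{1/2}\phi(s)+2V,\qquad-4\le s\le0.
\end{equation}

\subsection{Rough bounds}
We have $\psi(0,y)\ge-y^2/2-1$, so by \eqref{sub}
\begin{equation}\label{lb}
\psi(t,y)\ge-\frac{y^2}{2(1-t)}-C,\qquad-8\le t\le0.
\end{equation}
Iterating \eqref{hyp} with the help of \eqref{jen}, we find $S_{9/2}\psi(-4)(0)\le S_{1/2}\phi(0)(0)+CV\le CV$. So there is $y_0$ with $\psi(-4,y_0)+y_0^2/9\le CV$. By \eqref{lb}, $\psi(-4,y_0)\ge-y_0^2/10-C$, and therefore $y_0^2\le CV$. Now \eqref{sub} gives $\psi(-3,y)\le C(V+y^2)$. By \eqref{en} and Lemma \ref{l2}(b),
\begin{equation}\label{rough}
\int_{-3}^0\int_{y-1}^{y+1}u^2\le C(V+y^2),\qquad|u(t,y)|\le C(V+y^2)^{7/5}\quad(-2\le t\le0).
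\end{equation}
Finally, \eqref{hyp} and \eqref{lb} give $S_{1/2}\phi(t)(x)\ge-x^2/(1-2t)-CV$. Since $\phi(t,y)\ge S_{1/2}\phi(t)(x)-(x-y)^2$ for all $x$,
\begin{equation}\label{lb2}
\phi(t,y)\ge-\frac{y^2}{2(1-t)}-CV,\qquad-2\le t\le0.
\end{equation}

\subsection{A weighted energy estimate}
For $-2\le t\le0$, set
$$P=\frac{y^2}{1-2t},\qquad q=\phi+P,\qquad v=q_y,\qquad\la=V^{-19/20},$$
and write $\av f=\int_\R fe^{-\la q}\,dy$. By \eqref{lb2}, $q\ge y^2/30-CV$. So there is an interval $I=[-C\sqrt V,C\sqrt V]$ outside of which $q\ge y^2/60\ge V$. By \eqref{rough}, and since $V$ is large,
\begin{equation}\label{small}
|v|\le CV^{7/5}\ \text{ and }\ \la^3v^2\le CV^{-1/20}\ \text{ on }I,\qquad
\int_{\R\setminus I}(\la^{-1}+v^6)e^{-\la q}\,dy\le V^{-10}.
\end{equation}
We have $P_t=\frac12P_y^2$ and $\beta:=P_{yy}\in(0,2]$. Therefore
$$-q_t=\tfrac12v^2-P_yv+\al v_y-\al\beta+v_{yyy}.$$
Integration by parts takes the form $\av{f_y}=\la\av{vf}$. In particular,
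\begin{gather*}
\av{v^2v_y}=\tfrac\la3\av{v^4},\qquad\av{vv_{yy}}=\tfrac{\la^2}3\av{v^4}-\av{v_y^2},\\
3\av{v^2v_y^2}=\tfrac{\la^2}5\av{v^6}-\av{v^3v_{yy}},\qquad\la\av{P_yv}=\beta\av1.
\end{gather*}
It follows that
$$\la^{-1}\p_t\av1=-\av{q_t}\le\tfrac32\av{v^2}+\tfrac{\la^3}3\av{v^4}.$$
Next, with $g=v_y-\frac\la2v^2$, we have $\frac12\p_t\av{v^2}=-\av{gq_t}$. The five terms are
\begin{gather*}
\tfrac12\av{gv^2}=-\tfrac\la{12}\av{v^4},\qquad-\av{gP_yv}=\tfrac\beta2\av{v^2},\\
\al\av{gv_y}=\al\tfrac{\la^2}6\av{v^4}-\al\av{vv_{yy}},\qquad-\al\beta\av g=-\al\beta\tfrac\la2\av{v^2},\\
\av{gv_{yyy}}=-\av{v_{yy}^2}+2\la\av{vv_yv_{yy}}-\tfrac{\la^2}2\av{v^3v_{yy}}.
\end{gather*}
By Young's inequality and the identity for $\av{v^2v_y^2}$, the last one is at most $-\frac14\av{v_{yy}^2}+C\la^4\av{v^6}$. Also $|\av{vv_{yy}}|\le\frac14\av{v_{yy}^2}+\av{v^2}$. Altogether, $E=\av{v^2+\la^{-1}}$ satisfies
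$$E'\le CE-\tfrac\la8\av{v^4}+C\la^4\av{v^6}\le CE+CV^{-10}.$$
In the last step we used \eqref{small}: on $I$, the quartic term absorbs the sextic one.

\subsection{Conclusion of the proof}
Since $q(0,0)=0$ and $|v|\le CV^{7/5}$ on $I$, we have $E(0)\ge cV^{-7/5}$. By Gronwall's inequality, $E(s)\ge cV^{-7/5}$ for all $s\in[-2,0]$. On the other hand,
$$E(s)\le CV^{14/5+1/2}\max_Ie^{-\la q(s)}+CV^{-10}.$$
So for each such $s$ there is $y_1\in I$ with $q(s,y_1)\le5\la^{-1}\log V$.

By \eqref{rough}, we may choose $s\in[-2,-1]$ with $\int_{I+[-1,1]}u^2(s)\le CV^{3/2}$. Then $\phi^1(s,y_1)\le\phi(s,y_1)+CV^{3/4}$. Using \eqref{sub} and $y^2/(2-2s)\le P(s,y)$, we get
$$S_2\phi^1(-1)(0)\le S_{1-s}\phi^1(s)(0)+C\le q(s,y_1)+CV^{3/4}.$$
This is \eqref{goal}, and Proposition \ref{p1} is proved.\qed

\section{Estimates of the high-frequency tails}
We return to \eqref{ks}. By \eqref{jen}, \eqref{sub} and \eqref{super}, for $\si\le1$ and $s\ge8\si$,
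\begin{equation}\label{three}
S_\si\phi(s),\quad S_\si\phi^\si(s),\quad S_{2\si}\phi^\si(s-\si)\quad\text{differ by at most }C\si^{-1/2}.
\end{equation}
Using this at the times $s$ and $s-\si$, we obtain
\begin{equation}\label{step}
|S_\si\phi(s)-S_{2\si}\phi(s-\si)|\le C\si^{-1/2},\qquad s\ge9\si.
\end{equation}
Fix $t\ge L+10$, and put $h_\tau=S_\tau\phi(t-\tau)$ and $h=h_1$. By \eqref{step}, $|h_\si-h_{2\si}|\le C\si^{-1/2}$ for $\si\le1$, and $|h_\tau-h_{\tau+1}|\le C$ for integers $1\le\tau\le L+1$. Summing,
\begin{equation}\label{hh}
|h_\si-h|\le C\si^{-1/2}\quad(\si=1,\tfrac12,\tfrac14,\dots),\qquad|h_\tau-h|\le C\tau\quad(\tau=1,\dots,\lceil L\rceil).
\end{equation}
Let $p$ be the right derivative of the semiconcave function $h$. We estimate $p$ first, and then compare $u(t)$ with it.

\subsection{A logarithmic Oleinik inequality}
Since $h_\tau''\le1/\tau$, the choice $\tau=\lceil r\rceil$ in \eqref{hh} gives
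$$h(x+r)+h(x-r)-2h(x)\le C\min(r,r^2),\qquad0<r\le L.$$
Hence the slope of $h$ over $[x,x+2r]$ exceeds its slope over the left half by at most $C\min(1,r)$. It is smaller than the slope over the right half by at most the same amount. Halving repeatedly, we get for $x<y\le x+L$
\begin{equation}\label{ole}
p(y)-C\log(2+y-x)\le\frac{h(y)-h(x)}{y-x}\le p(x)+C\log(2+y-x).
\end{equation}
With $y=x+L$, this shows that
\begin{equation}\label{pinf}
|p|\le C\log L.
\end{equation}

Since $p$ increases only logarithmically, its large drops are rare. Let $\omega_r(x)$ be the oscillation of $p$ over $[x,x+r]$, $1\le r\le L/2$. We claim that
\begin{equation}\label{dist}
|\{x\in[0,L):\omega_r(x)>A\}|\le CLre^{-cA},\qquad A>0.
\end{equation}
This is trivial unless $A$ exceeds a large multiple of $\log(2+r)$. In that case, by \eqref{ole}, $\omega_r(x)>A$ means that $p$ drops by more than $A$ somewhere in $[x,x+r]$. Take a maximal family of such intervals which are disjoint modulo $L$, say $n$ of them. The $n$ drops have to be recovered on the $n$ gaps between them. By \eqref{ole} and concavity of the logarithm, $nA\le Cn\log(2+L/n)$. So $n\le CLe^{-cA}$. By maximality, the set in \eqref{dist} has measure at most $2rn$, which proves the claim.

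Now define
$$B(x)=1+\sup_y\frac{|p(y)-p(x)|}{1+|y-x|}.$$
We have $B\le1+C\mathcal M\omega_1$, where $\mathcal M$ is the Hardy-Littlewood maximal operator. By Jensen's inequality, $e^{c\mathcal M\omega_1}\le\mathcal M(e^{c\omega_1})$. Hence \eqref{pinf}, \eqref{dist} and the $L^2$ boundedness of $\mathcal M$ yield
\begin{equation}\label{B}
B\le C\log L,\qquad\int_0^Le^{cB}\,dx\le CL.
\end{equation}

\subsection{Pointwise estimates}
\begin{lemma}\label{l3}
For all $x$ and all $n\ge1$,
$$|u(t,x)-p(x)|\le CB(x),\qquad|\p_x^nu(t,x)|\le C^nn!\,B(x)^{1+n/3}.$$
\end{lemma}
\begin{proof}
Let $B=B(x)$. By the symmetries, we move $(t,x)$ to the origin and assume $h(0)=p(0)=0$. Then $|h(y)|\le B|y|(1+|y|)$. Let $\si$ be the largest power of $2$ not exceeding $B^{-4/3}/16$, and apply the scaling with $r=\si^{1/4}$. In the new variables, $|h(y)|\le(|y|+y^2)/8$. With $\psi=\phi^1$, \eqref{three} and \eqref{hh} give
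$$|S_1\psi(-1)-h|+|S_2\psi(-2)-h|\le C,\qquad\psi(0)\ge S_2\psi(-1)-C\ge S_1h-C.$$
Thus $\psi(0,y)\ge-C$ for $|y|\le1$.

Let $y_0$ be a minimizing point for $S_2\psi(-2)(0)$. Then
$$\psi(-2,y_0)+\tfrac14y_0^2\le C,\qquad\psi(-2,y_0)+\tfrac14(y_0\pm1)^2\ge-C.$$
So $|y_0|\le C$, and by \eqref{sub}, $\psi(-1,y)\le C$ for $|y|\le1$. Now \eqref{en} gives $\iint_{Q_1}u^2\le C$. By Lemma \ref{l2}, $|\p_x^nu(0,0)|\le C^{n+1}n!$ for $n\ge0$. Undoing the scaling multiplies this bound by $r^{-3-n}\le(CB^{1/3})^{3+n}$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
The $L^\infty$ bound for the derivatives follows from Lemma \ref{l3} and \eqref{B}. By \eqref{B} we also have $\int_0^LB^m\le(Cm)^mL$ for $m\ge1$. Hence for $n\ge1$
\begin{equation}\label{der}
\|\p_x^nu(t)\|_{L^2}\le L^{1/2}\Big(Cn\min\{n,\log L\}^{1/3}\Big)^n.
\end{equation}
Now $\|P_{>M}u\|_{L^2}\le M^{-n}\|\p_x^nu\|_{L^2}$. We take for $n$ the integer part of a small multiple of $\max\{M^{3/4},M(\log L)^{-1/3}\}$, or $n=1$ if this integer part is zero. This gives \eqref{tail}.\qed

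\section{Estimates of the Sobolev norms and of the energy}
\subsection{Proof of Corollary \ref{cor1}}
For $s\ge1$, interpolate in \eqref{der}. For $0<s<1$ we use
$$\|u\|_{\dot H^s}^2=C_s\int_0^\infty\|u(\cdot+r)-u\|_{L^2}^2\frac{dr}{r^{1+2s}}.$$
By \eqref{der}, $\|u(\cdot+r)-u\|_{L^2}\le CrL^{1/2}$. For $1\le r\le L/2$, Lemma \ref{l3}, \eqref{dist} and \eqref{B} give
$$\|u(\cdot+r)-u\|_{L^2}\le\|\omega_r\|_{L^2}+C\|B\|_{L^2}\le CL^{1/2}\log(2+r).$$
By periodicity, the final bound holds for all $r$. So the integral is at most $C_sL$.\qed

\subsection{Proof of Theorem \ref{t2}}
The $L^\infty$ bound follows from Lemma \ref{l3}, \eqref{pinf} and \eqref{B}.

For the $L^2$ bound, let $g_j=h_{2^j}$, $0\le j\le j_0$, where $2^{j_0}\le L<2^{j_0+1}$. The measure $g_j''$ has mean zero and is bounded above by $2^{-j}$. So its total variation over a period is at most $2^{1-j}L$. By \eqref{hh},
$$\|g_j'\|_{L^2}^2-\|g_{j+1}'\|_{L^2}^2=-\int_0^L(g_j-g_{j+1})(g_j''+g_{j+1}'')\le CL.$$
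Since $|g_{j_0}'|\le4$, summation gives $\|p\|_{L^2}^2\le CL\log L$. Also $\|u(t)-p\|_{L^2}\le CL^{1/2}$, by Lemma \ref{l3} and \eqref{B}. This proves \eqref{low}.

For \eqref{mean}, we may assume that $T$ is an integer. Let $m(s)=\min\phi(s)$. By \eqref{step}, $|m(s)-m(s-1)|\le C$ for $s\ge9$, and by \eqref{three}, $\min\phi^1(s)\le m(s)+C$ for $s\ge8$. With $\tau=\lfloor L\rfloor$, \eqref{sub} gives
$$\frac1L\int_0^L\phi(t)\le\max\phi^1(t)\le\min\phi^1(t-\tau)+CL\le m(t)+CL.$$
Integrating \eqref{hj}, we conclude that
$$\frac1{2L}\int_t^{t+T}\|u\|_{L^2}^2=\frac1L\int_0^L\big(\phi(t)-\phi(t+T)\big)\le m(t)-m(t+T)+CL\le CT.\qquad\qed$$

\section{Solutions of size $\log L$ on the attractor}
The upper bound in Theorem \ref{t3} is contained in Theorem \ref{t2}, so we turn to the lower bound. The notation in this section is independent of that in Sections 2--5.

Here is the heuristic picture. For rolls of small amplitude, a slow modulation $\nu$ of the wavelength and the local mean $U$ approximately solve the elliptic system $\nu_t=U_y$, $U_t=-c_0^2\nu_y$. This system is solved by the real and imaginary parts of a logarithm. Thus $U$ can be logarithmically large while $\nu$ stays small. We construct an exact solution of this kind for $t\le0$, by a contraction argument.

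\subsection{Rolls and their spectra}\label{s61}
Let $\Lambda(q)=q^2-q^4$. Bifurcation from a simple eigenvalue \cite{CR} gives odd $2\pi$-periodic solutions $R(y)=\sum_{j\ge1}b_j\sin jy$ of
$$kRR'+k^2R''+k^4R''''=0.$$
They depend analytically on the small parameter $a=b_1$, in every Sobolev space, and $a\mapsto-a$ corresponds to the shift by $\pi$. The first two Fourier modes of the equation give
$$b_2=-\frac{a^2}{24}+O(a^4),\qquad k=1-\frac{a^2}{96}+O(a^4),$$
and the remaining part of $R$ is $O(a^3)$. The function $R(kx)$ is a steady solution of KS. Let
$$\cl z=-k(Rz)'-k^2z''-k^4z'''',\qquad\cl_\xi=e^{-i\xi y}\cl e^{i\xi y},$$
where $\cl_\xi$ acts on $L^2(\R/2\pi\Z)$. Put $\rho=3/8$.

\begin{lemma}\label{l4}
For all sufficiently small $a>0$ the following hold.
\begin{itemize}
\item[(i)] Zero is an eigenvalue of $\cl_0$ of algebraic multiplicity two. The other eigenvalues have negative real parts.
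\item[(ii)] As $\xi\to0$, the two small eigenvalues of $\cl_\xi$ are $\la_\pm(\xi)=\pm c_0|\xi|+O(\xi^2)$, with $c_0>1$.
\item[(iii)] For $0<|\xi|\le1/2$, no eigenvalue of $\cl_\xi$ has real part $\rho|\xi|$.
\end{itemize}
\end{lemma}

The proof is given in Section \ref{s66}. We fix such an $a$, on which the constants may now depend, but they never depend on $L$. Since $k'(a)\ne0$, the nearby rolls form an analytic family $R_J$, parametrized by the reciprocal $J$ of the wave number. Let $J_0=1/k$ and $\dot R=\p_JR_J|_{J=J_0}$.

\subsection{The equation in moving coordinates}
Choose an odd integer $N$ with $\nu_0:=L/(2\pi N)-J_0=O(1/L)$. We look for $\theta(t,y)$ and $w(t,y)$, $2\pi N$-periodic in $y$, such that
\begin{equation}\label{ans}
u\big(t,(J_0+\nu_0)y+\theta\big)=\theta_t+R_J(y)+w,\qquad J=J_0+\nu,\quad\nu=\nu_0+\theta_y.
\end{equation}
With $D=J^{-1}\p_y$, the KS equation becomes
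\begin{equation}\label{mov}
\big(\p_t+(R_J+w)D+D^2+D^4\big)(\theta_t+R_J+w)=0.
\end{equation}
We call $\p_y^jw$ $(j\le4)$ and $\p_y^j\nu_t$, $\p_y^j\nu_y$ $(j\le3)$ the \emph{basic quantities}. The left side of \eqref{mov} is $\p_t(\theta_t+w)$ plus a polynomial in the basic quantities. The coefficients $c(y,\nu)$ of this polynomial are analytic in $\nu$, with values in $H^1(\R/2\pi\Z)$. There is no constant term, because each $R_J$ is a steady state.

Let $\ct(\theta,w)$ be $\p_t(\theta_t+w)$ plus the linear terms, with their coefficients evaluated at $\nu=0$. Then \eqref{mov} reads
$$\ct(\theta,w)=\mathcal N(\theta,w),$$
where each term of $\mathcal N$ either contains at least two basic quantities, or contains one and has a coefficient which vanishes at $\nu=0$. The operator $\ct$ is the linearized KS operator applied to the first variation of $u$ in \eqref{ans}. That is,
\begin{equation}\label{T}
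\ct(\theta,w)=(\p_t-\cl)z,\qquad z=\theta_t-k\theta R'+\theta_y\dot R+w.
\end{equation}

\subsection{The function space}
For $f=\sum_{q\in\Z/N}\hat f(q)e^{iqy}$, let $\|f\|^2=N\sum|\hat f(q)|^2$. Write $q=n+\xi$ with $n\in\Z$ and $|\xi|<1/2$. Let $f_n$ be the part of $f$ with a given $n$, and $\Pi_hf$ the part with $|\xi|\le h$. By Cauchy-Schwarz,
\begin{equation}\label{cs}
\sum_\xi|\hat f(n+\xi)|\le\|f_n\|,\qquad\sum_{0<|\xi|\le h}|\hat f(n+\xi)|\le\sqrt{2h}\,\|\Pi_hf_n\|.
\end{equation}
Let $W^r$ be the multiplier $e^{r|\xi|}$, and note that $|\xi|=\operatorname{dist}(q,\Z)$ is subadditive in $q$. For $t\le0$, put $\tau=1+|t|$ and $f^\sharp(t)=W^{\rho|t|}f(t)$. Define
$$[f]=\sup_{t\le0}\ \sup_{0\le r\le\rho|t|}\tau^{1/4}(1+\rho|t|-r)^{1/4}\|W^rf(t)\|,\qquad\|f\|_Y=\sum_n[f_n].$$
Let $Y$ be the Banach space of functions with finite norm whose Fourier coefficients are continuous in $t$. By \eqref{cs}, $\sup|f|\le\|f\|_Y$. Finally, let $\Omega(\tau,h)=\tau^{-1/4}(h+1/\tau)^{1/4}$.

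\begin{lemma}\label{l5}
\begin{itemize}
\item[(i)] $[f]$ is comparable to $\sup_{t\le0,\,0<h\le1}\|\Pi_hf^\sharp(t)\|/\Omega(\tau,h)$.
\item[(ii)] $\|fg\|_Y\le3\|f\|_Y\|g\|_Y$, and multiplication by $e^{imy}$, $m\in\Z$, is an isometry of $Y$.
\item[(iii)] Let $\nu$ have frequencies $|q|<1/2$ and constant mean. Then both $\sup|\nu|$ and the norm of multiplication by $\nu$ on $Y$ are at most
$$C\Big(\sup_h\|\Pi_h\nu(0)\|_{L^\infty}+[\nu_t]+[\nu_y]\Big).$$
\end{itemize}
\end{lemma}
\begin{proof}
(i) With $r=\max(0,\rho|t|-1/h)$ we have $\|\Pi_hf^\sharp\|\le e\|W^rf\|\le C\Omega(\tau,h)[f]$. Conversely, given $r$, let $h=(1+\rho|t|-r)^{-1}\ge1/\tau$. Splitting the frequencies dyadically,
$$\|W^rf\|\le C\sum_{j\ge0}e^{-2^{j-1}}\|\Pi_{\min(2^jh,1)}f^\sharp\|.$$
If the supremum in (i) equals one, this is at most $C\tau^{-1/4}h^{1/4}$, as required.

(ii) By subadditivity and \eqref{cs}, $\|W^r(f_ng_m)\|\le\|W^rf_n\|\,\|W^rg_m\|$. So $[f_ng_m]\le[f_n][g_m]$, and $f_ng_m$ has at most three nonzero parts. The second claim is clear.

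(iii) We use (i) and \eqref{cs}. The frequencies $|\xi|\le1/\tau$ contribute at most $C[\nu_y]$ to
$$\Sigma=\sum_\xi|\hat\nu(t,\xi)|\big(e^{\rho|t||\xi|}-1\big)+\sum_{|\xi|>1/\tau}|\hat\nu(t,\xi)|.$$
A dyadic block $|\xi|\sim h\ge1/\tau$ contributes at most $C(\tau h)^{-1/4}[\nu_y]$. Hence $\Sigma\le C[\nu_y]$. Moreover,
$$\|\Pi_{1/\tau}(\nu(t)-\nu(0))\|_{L^\infty}\le C\tau^{-1/2}\int_t^0(1+|s|)^{-1/2}ds\,[\nu_t]\le C[\nu_t].$$
This bounds $\sup|\nu|$. For $r\le\rho|t|$, the Fourier coefficients of $W^r(\nu f)-\nu W^rf$ are dominated by the convolution of $|\hat\nu|(e^{r|\xi|}-1)$ with $|\widehat{W^rf}|$. So $\|W^r(\nu f)\|\le(\sup|\nu|+\Sigma)\|W^rf\|$. We apply this to each $f_n$.
\end{proof}

\subsection{The linear problem}
For $\theta$ with frequencies $|q|<1/2$, the basic quantities are controlled in $Y$ by
$$\|(\theta,w)\|_Z=[\theta_{ty}]+[\theta_{yy}]+\sum_n(1+n^4)[w_n].$$
Below, $\theta$ and $\theta_t+w$ are $C^1$ in time, mode by mode, which is all that \eqref{mov} requires.

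\begin{lemma}\label{l6}
There is $\xi_0\in(0,1/2)$ such that the following hold, with the frequencies of $\theta$ and $\theta^*$ in $[-\xi_0,\xi_0]$.
\begin{itemize}
\item[(a)] There is a linear map $\mathcal G:F\mapsto(\theta,w)$ on $Y$ with $\ct(\theta,w)=F$, $\theta(0)=0$ and
$$\|(\theta,w)\|_Z\le C\|F\|_Y,\qquad\operatorname{osc}\theta_t(0)\le C\|F\|_Y\log N.$$
\item[(b)] There is a solution of $\ct(\theta^*,w^*)=0$ with $\|(\theta^*,w^*)\|_Z\le C$ and
$$\theta^*_y(0,y)=\sum_{1\le j\le\xi_0N}\frac{\sin(jy/N)}j,\qquad\operatorname{osc}\theta_t^*(0)\ge\log N-C.$$
\end{itemize}
\end{lemma}
\begin{proof}
Since $\ct$ is real, it is enough to find complex solutions and take real parts. Let $\|F\|_Y=1$. Put $z^\xi=\sum_n\hat z(n+\xi)e^{iny}$, and let $|\cdot|$ be the normalized norm of $L^2(\R/2\pi\Z)$. By \eqref{T}, we have to solve $\p_tz^\xi=\cl_\xi z^\xi+F^\xi$, where
$$z^\xi=\hat\theta e_1+\hat\theta_te_2+w^\xi,\qquad e_1=-kR'+i\xi\dot R,\quad e_2=1.$$
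The weight $\sharp$ replaces $\cl_\xi$ by $\cl_\xi-\rho|\xi|$. By Lemma \ref{l5}(i), $\|\Pi_hF^\sharp(t)\|\le C\Omega(\tau,h)$.

\emph{The critical modes.} For $|\xi|\le\xi_0$, with $\xi_0$ small, let $\mathsf P$ be the spectral projection of $\cl_\xi$ for $\la_\pm(\xi)$. It is analytic in $\xi$. For $\theta=e^{i\xi y}$ and $w=0$, all basic quantities are $O(\xi^2)$. So \eqref{T} gives $\cl_\xi e_1=O(\xi^2)$. Also $\cl_\xi e_2=e_1+O(\xi)$. Since $\cl_\xi$ is boundedly invertible on the range of $1-\mathsf P$,
$$\mathsf Pe_1=e_1+O(\xi^2),\qquad\mathsf Pe_2=e_2+O(\xi).$$
We define $\hat\theta$ and $U$ by $\mathsf Pz^\xi=\hat\theta\,\mathsf Pe_1+U\mathsf Pe_2$, and put $\mathbf y=(|\xi|\hat\theta,U)$. Then
\begin{equation}\label{crit}
\hat\theta_t-U,\qquad U_t,\qquad w^\xi-(1-\mathsf P)z^\xi\qquad\text{are }O\big(|\xi||\mathbf y|+|F^\xi|\big).
\end{equation}
For $\xi=0$, we solve for $\hat\theta$ and $U$ with zero data at $t=0$. They do not enter the norms to be estimated.

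For $\xi\ne0$ we have $\mathbf y_t=|\xi|M_\xi\mathbf y+O(|F^\xi|)$. The matrix $M_\xi$ has first row $(0,1)+O(\xi)$ and eigenvalues $\pm c_0+O(\xi)$. So its eigenvectors are $(1,\pm c_0)+O(\xi)$. We integrate the decaying component from $t=-\infty$. We integrate the growing one backwards from $t=0$, choosing its value there so that $\hat\theta(0)=0$. Since $c_0-\rho>1/2$,
$$|\mathbf y^\sharp(t)|\le C\int_{-\infty}^0e^{-|\xi||t-s|/2}|F^{\sharp\xi}(s)|\,ds.$$
We now use Minkowski's inequality, and the bound $h\int_0^\infty e^{-h|\tau-s|/4}s^{-\gamma}ds\le Ch^\gamma(1+\tau h)^{-\gamma}$ for $\gamma=\frac14,\frac12$. This gives
\begin{equation}\label{ann}
\Big(N\sum_{h/2<|\xi|\le h}|\xi\mathbf y^\sharp(t)|^2\Big)^{1/2}\le Ch\int_{-\infty}^0e^{-h|t-s|/4}\Omega(1+|s|,h)\,ds\le\frac{Ch^{1/2}}{(1+\tau h)^{1/4}}.
\end{equation}
Summed over $h,h/2,h/4,\dots$, the right side is at most $C\Omega(\tau,h)$. By \eqref{crit} and Lemma \ref{l5}(i), $[\theta_{ty}]+[\theta_{yy}]\le C$. By \eqref{ann} and \eqref{cs}, each of the $O(\log N)$ dyadic blocks contributes at most $C$ to $\sum_{\xi\ne0}|\mathbf y(0)|$. Since $\sum_\xi|F^\xi(0)|\le1$, we obtain $\operatorname{osc}\theta_t(0)\le C\log N$.

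\emph{The other modes.} It remains to find $(1-\mathsf P)z^\xi$ for $|\xi|\le\xi_0$, and $z^\xi=w^\xi$ for $|\xi|>\xi_0$. On these subspaces, the sectorial operators $\cl_\xi-\rho|\xi|$ have no spectrum on the imaginary axis, by Lemma \ref{l4}. By compactness in $\xi$, they have a uniform exponential dichotomy. We integrate the stable part from $-\infty$ and the unstable part from $0$. The weighted solution is then bounded by $C\int_{-\infty}^0e^{-c|t-s|}|F^{\sharp\xi}(s)|\,ds$. Since $\int e^{-c|t-s|}\Omega(1+|s|,h)\,ds\le C\Omega(\tau,h)$, this and \eqref{crit} give $[w]\le C$.

\emph{Regularity in $n$.} We have $(\p_t-\cl)w=G-\theta_{tt}$, where $\|G\|_Y\le C$ by the bounds for $\theta$. For $|n|\ge2$ the term $\theta_{tt}$ does not contribute, and $\Lambda(kq)\le-cn^4$. Duhamel's formula for each Fourier mode gives
$$n^4[w_n]\le C[G_n]+C|n|\sum_m|b_{|n-m|}|\,[w_m],$$
where $b_0=0$. Inserting $[w_m]\le C$, we get $\sum|n|[w_n]\le C$. Inserting this in turn, we get $\sum n^4[w_n]\le C$. This proves (a).

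For (b), let $\theta^*(0,y)=-\sum_{1\le j\le\xi_0N}Nj^{-2}\cos(jy/N)$. Take for $z^\xi$ the eigensolution with eigenvalue $\la_+(\xi)$ and this value of $\hat\theta(0)$. Then $|\xi\mathbf y^\sharp(t)|\le CN^{-1}e^{-|\xi||t|/2}$. So the final bound in \eqref{ann} holds, and $\|(\theta^*,w^*)\|_Z\le C$ as before. The function $\theta_t^*(0)$ has mean zero, and
$$\theta^*_t(0,0)=-\sum_{1\le j\le\xi_0N}\frac N{j^2}\Big(\frac{c_0j}N+O\Big(\frac{j^2}{N^2}\Big)\Big)=-c_0\log N+O(1).\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{t3}}
Let $\ve>0$ be small, and let $L$ be so large that $|\nu_0|\le\ve$. For real $F$ with $\|F\|_Y\le\ve$, set
$$(\theta,w)=\ve(\theta^*,w^*)+\mathcal GF.$$
The basic quantities have norm $O(\ve)$ in $Y$. The partial sums of $\sum j^{-1}\sin jx$ are uniformly bounded. So by Lemma \ref{l5}(iii), both $\sup|\nu|$ and the norm of multiplication by $\nu$ are $O(\ve)$. For two choices $F,\tilde F$, multiplication by $\nu-\tilde\nu$ has norm at most $C\|F-\tilde F\|_Y$.

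We expand the coefficients of $\mathcal N$ in powers of $\nu$ and use Lemma \ref{l5}(ii). It follows that $F\mapsto\mathcal N(\theta,w)$ has values of norm $O(\ve^2)$ and Lipschitz constant $O(\ve)$. For a small $\ve$, independent of $L$, it therefore has a fixed point, with $\|F\|_Y\le C\ve^2$.

Since $J>0$, formula \eqref{ans} now defines an $L$-periodic solution $u$ of the KS equation for $t\le0$. It is continuous in time with values in $H^4$, and hence smooth. The functions $R_J$ and $w$ are bounded, so Lemma \ref{l6} gives
$$\operatorname{osc}u(0)\ge(\ve-C\ve^2)\log N-C\ge c\log L,$$
if $\ve$ is small and $L$ is large. A Galilean transformation makes the conserved mean of $u$ zero, without changing the oscillation. We continue $u$ to $t>0$. By Theorem \ref{t2}, applied from arbitrarily early times, $u$ is bounded for $t\in\R$. Thus $u(0)\in\mathcal A_L$.\qed

\subsection{Proof of Lemma \ref{l4}}\label{s66}
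In the basis $e^{iny}$, and with $b_{-j}=-b_j$, the matrix of $\cl_\xi$ is
$$\Lambda(k(n+\xi))\delta_{nm}-\tfrac k2(n+\xi)b_{n-m}.$$
It differs from the diagonal matrix $\Lambda(n+\xi)$ by a perturbation of relative size $O(a)$. Reversing $n$ changes the sign of $\xi$, and conjugating with $(-1)^n$ changes the sign of $a$. So we may take $\xi\ge0$.

\subsubsection{$\xi$ near $0$}
For small $\xi$ and $a$, three eigenvalues are close to $0$ and the others have real part less than $-1$. We eliminate the modes $|n|\ge2$. The three eigenvalues are then the zeros, with multiplicity, of the determinant $\Delta(\la,\xi,a)$ of the Schur complement of $\la-\cl_\xi$ on the modes $-1,0,1$. This function is analytic, and it is even in $\xi$ and in $a$.

Give $\la$, $\xi$ and $a^2$ weight one, and let $\mu=a^2/48$. To leading order, the Schur complement is
$$\begin{pmatrix}\la-2\xi+\mu&a/2&-\mu\\a\xi/2&\la&-a\xi/2\\-\mu&a/2&\la+2\xi+\mu\end{pmatrix}.$$
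For instance, the last entry consists of $\la-\Lambda(k(1+\xi))\approx\la+2\xi-\mu$ and of the contribution $a^2/24$ of the mode $n=2$. In each entry, the error has weight at least one higher than the terms shown. This follows from the parity in $a$, and from the factor $\xi$ in the row $n=0$ of $\cl_\xi$. Hence, up to terms of weight at least four, $\Delta$ equals
$$\Delta_0=\la(\la^2-4\xi^2)+\frac{a^2}{24}(\la^2-24\xi^2).$$
Since $\cl_0R'=0$ and $\cl_01=-kR'$, $\Delta(\la,0,a)$ is divisible by $\la^2$. As $\Delta$ is even in $\xi$, all its terms have degree at least two in $(\la,\xi)$. Thus, with $s=|\la|+\xi$,
$$|\Delta-\Delta_0|\le Cs^2(s+a^2)^2.$$
At $\xi=0$ the third zero is $-a^2/24+O(a^4)$, which gives (i). The part of $\Delta$ which is quadratic in $(\la,\xi)$ gives (ii), with $c_0^2=24+O(a^2)$.

For (iii), it is enough to show that $|\Delta_0|\ge cs^2(s+a^2)$ when $\operatorname{Re}\la=\rho\xi$. By homogeneity and compactness, this follows if
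$$\gamma_1\la(\la^2-4\xi^2)+\gamma_2(\la^2-24\xi^2)\ne0$$
whenever $\operatorname{Re}\la=\rho\xi$, $s=1$, $\gamma_1,\gamma_2\ge0$ and $\gamma_1+\gamma_2=1$. This is clear if $\xi=0$, $\gamma_1=0$ or $\gamma_2=0$. Otherwise, a zero would give a root $\ell=\la/\xi$, with real part $\rho$, of
$$\ell^3-4\ell+\gamma(\ell^2-24),\qquad\gamma>0.$$
This cubic is negative at $\ell=2$, so it has a real root $\ell_1>2$. The other two roots have sum $-\gamma-\ell_1<0$ and product $24\gamma/\ell_1>0$, so their real parts are negative. Thus no root has real part $\rho$. This proves (iii) for $\xi$ and $a$ below absolute constants.

\subsubsection{$\xi$ near $1/2$}
Let $\xi=\frac12-\delta$. For small $\delta$ and $a$, only the two eigenvalues coming from the modes $n=0,-1$ are in the closed right half plane. By first order perturbation theory, they are the eigenvalues of
$$\frac3{16}I+\begin{pmatrix}-\delta/2&-a/4\\-a/4&\delta/2\end{pmatrix}+O(\delta^2+a^2).$$
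So they equal $\frac3{16}\pm\frac12(\delta^2+a^2/4)^{1/2}+O(\delta^2+a^2)$. Since $\rho\xi=\frac3{16}-\frac38\delta$ and $\frac38<\frac12$, (iii) holds for $\delta$ and $a>0$ below absolute constants.

\subsubsection{The remaining $\xi$}
For $0<\xi<1/2$ we have $\Lambda(\xi)<\frac38\xi<\Lambda(1-\xi)$, while $\Lambda(n+\xi)<0$ for $n\ne0,-1$. So (iii) holds at $a=0$. By continuity, it holds for small $a$ on any compact subinterval of $(0,1/2)$. This completes the proof of Lemma \ref{l4}.\qed

\end{document}
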